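\documentclass[a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BM}{\mathbb{M}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\rc}{\mathrm{c}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pt}{\smallskip\noindent}

\begin{document}
\title{Simplicial operator systems and a noncommutative Barker theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barker conjectured, and Aubrun, Lami, Palazuelos and Pl\'avala proved, that two finite dimensional cones have a unique tensor product only if one of them is simplicial. We prove the operator system counterpart, with no restriction on dimension. The commuting and maximal tensor products of two unital complete operator systems coincide if and only if the bidual of one of them is a von Neumann algebra. In particular, the minimal and maximal tensor products of two finite dimensional unital operator systems coincide if and only if one of them is a $C^*$-algebra.

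This follows from a dichotomy for an arbitrary complete operator system $S$ with a generating cone. Either every principal order ideal of the operator system dual $S^\mathrm{d}$ is a von Neumann algebra, or the system of $3\times 3$ tridiagonal matrices is an approximate retract of the matrix spaces over $S$. We also characterize von Neumann algebras and their operator system preduals by a single matrix completion property, and show that Kavruk's four dimensional test system detects nuclearity of all unital complete operator systems.
\end{abstract}

\maketitle

\section{Introduction}

Choi and Effros \cite{CE} showed that finite dimensional unital operator systems are closed under duality, and Farenick and Paulsen \cite{FP} showed that this duality exchanges the minimal and maximal tensor products. With tensor products in infinite dimensions as one motivation, Ng \cite{Ng} attached a dual operator system $S^\rd$ to a complete, not necessarily unital, operator system $S$; see also \cite{HKM,JN}. Recently, Ng and Tan \cite{NT} added a predual construction $V\mapsto V_\#$ and proved that the two constructions invert each other precisely on the \emph{tight} operator systems.

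In the commutative theory, a central use of duality is to recognize simplices. By a theorem of And\^o \cite{Ando}, a Banach space with a closed normal generating cone has the Riesz decomposition property if and only if its dual is a lattice. Namioka and Phelps \cite{NP} showed that simplices are also the compact convex sets that have a unique tensor product with every other one. Barker \cite{Bar} conjectured a much stronger statement about individual pairs: two finite dimensional cones have a unique tensor product only if one of them is simplicial. This was proved some forty years later by Aubrun, Lami, Palazuelos and Pl\'avala \cite{ALPP}. The case of state spaces of $C^*$-algebras is treated by Musat and R{\o}rdam \cite{MR}.

For unital operator systems, the minimal, commuting and maximal tensor products were introduced in \cite{KPTT}. The role of simplices is played by the \emph{$C^*$-systems} of Kirchberg and Wassermann \cite{KW}, that is, the systems whose biduals are von Neumann algebras. Kennedy and Shamovich \cite{KS} identified their state spaces as the noncommutative Choquet simplices. Kavruk \cite{Ka20} proved that $S$ is a $C^*$-system if and only if $S\otimes_\rc T=S\otimes_{\max}T$ for \emph{every} $T$. Likewise, a finite dimensional $S$ is a $C^*$-algebra if and only if $S\otimes_{\min}T=S\otimes_{\max}T$ for \emph{every} $T$ (see \cite{HP}). For an individual pair, the tensor products have been separated in particular families, such as group systems and noncommutative cubes \cite{FKPT}, Toeplitz systems \cite{Far} and graph systems \cite{DR,KPTT}. We know of no earlier general criterion.

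This leaves two questions.
\begin{enumerate}[Q1).]
\item Which duals $S^\rd$ are preduals $M_\#$ of von Neumann algebras, and what takes the place of the Riesz decomposition property?
\item For which individual pairs of operator systems does the maximal tensor product agree with the commuting one or, in finite dimensions, with the minimal one?
\end{enumerate}

We answer both. The answers involve the operator system $E\subseteq\BM_3$ of tridiagonal matrices. Let $S$ and $T$ be complete operator systems with generating cones (for instance, tight ones), and let $V$ be a dual operator system.
\begin{enumerate}[(i).]
\item Every completely positive map $E\to\BM_n(V)$ has a completely positive extension to $\BM_3$ if and only if every principal order ideal of $V$ is a von Neumann algebra (Theorem \ref{thm:dual}). We call $S$ \emph{simplicial} when $S^\rd$ has this property.
\item Either $S$ is simplicial, or $\id_E$ is a limit of compositions $E\to\BM_n(S)\to E$ of completely positive maps, but not both (Theorem \ref{thm:dich}). A unital $S$ is simplicial if and only if it is a $C^*$-system, if and only if $S^\rd\cong M_\#$ for a von Neumann algebra $M$ (Corollary \ref{cor:predual}).
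\item For unital $S$ and $T$, one has $S\otimes_\rc T=S\otimes_{\max}T$ if and only if $S$ or $T$ is a $C^*$-system. In finite dimensions, $S\otimes_{\min}T=S\otimes_{\max}T$ if and only if $S$ or $T$ is a $C^*$-algebra (Theorem \ref{thm:barker}).
\item With or without units, all completely positive maps $S\to\BM_n(T^\rd)$ factor locally through $C^*$-algebras if and only if $S$ or $T$ is simplicial (Theorem \ref{thm:factor}).
\end{enumerate}

As an application, Kavruk's test system, which was known to detect nuclearity of $C^*$-algebras \cite{Ka15} and of $C^*$-systems \cite{Ka20}, detects nuclearity of all unital complete operator systems (Corollary \ref{cor:detect}).

Statement (iii) cannot be obtained by applying \cite{ALPP} at a fixed matrix level. Indeed, for each $n$ there are two finite dimensional systems, neither a $C^*$-algebra, whose minimal and maximal cones agree up to level $n$ (see the end of Section \ref{sec:tensor}). We share with \cite{ALPP} the plan of finding one small obstruction in every non-simplex and then applying the CHSH inequality. Our obstruction is found by different means. In the unital case it comes from the maximal dilations of Dritschel and McCullough \cite{DM}, and the key step is Proposition \ref{prop:rigid}. The general case is reduced to the unital one by passing to order ideals of $S^\rd$.

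Completion of band matrices goes back to Dym and Gohberg \cite{DG}, and its duality with the splitting of positive matrices to Paulsen, Power and Smith \cite{PPS}. The completion property used here holds in all von Neumann algebras. It therefore differs from the matricial Riesz properties that characterize the weak expectation property (see \cite{Lup}).

\section{Preliminaries}

We follow the terminology of \cite{NT}. Thus an \emph{operator system} is a self-adjoint subspace of some $\CL(H)$ with the inherited matrix norm and matrix cone. It is \emph{unital} if it contains the identity, and it is a \emph{dual operator system} if it is weak$^*$-closed. It has a \emph{generating cone} if $S_\sa=S_+-S_+$. A \emph{matrix ordered space} is any $^*$-vector space with a matrix cone. We write ``cp'' for ``completely positive''. A unital operator system is said to \emph{be} a $C^*$-algebra, or a von Neumann algebra, if it is unitally completely order isomorphic to one. A \emph{$C^*$-system} is a unital complete operator system whose bidual is a von Neumann algebra.

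The cone $\BM_n(S^*)_+$ consists of the bounded cp maps $S\to\BM_n$. The pairing
\begin{equation}\label{eq:pair}
(f,x):={\sum}_{k,l}f_{kl}(x_{kl})\qquad (f\in\BM_n(S^*);\ x\in\BM_n(S))
\end{equation}
identifies $\BM_n(S^*)$ with $\BM_n(S)^*$ as matrix ordered spaces (see \cite[\S 4]{CE} or \cite[\S 2]{JN}). Duals of bounded cp maps are cp. If $F$ is a finite dimensional unital operator system, then so is $F^*$, with any faithful state as its unit \cite[Corollary 4.5]{CE}.

We need only the following facts about $S^\rd$ and $V_\#$.

\begin{lem}\label{lem:NT}
Let $S$ be a complete operator system with a generating cone, and let $V$ be a dual operator system.

\pt (a) $S^{**}$ is a dual operator system, and $\BM_n(S)_+$ is weak$^*$-dense in $\BM_n(S^{**})_+$.

\pt (b) $S^\rd$ is a dual operator system with a generating cone. The canonical map $S^*\to S^\rd$ is a Banach space isomorphism, a weak$^*$-homeomorphism and a complete order isomorphism. Moreover, $S^\rd\cong(S^{**})_\#$ as operator systems.

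\pt (c) If $V$ has a generating cone, then $V_\#$ is a complete operator system with a generating cone, and the canonical map $V_*\to V_\#$ is a Banach space isomorphism and a complete order isomorphism.

\pt (d) Positive maps from $S$ to operator systems are bounded, and every cp map $S\to V$ extends to a weak$^*$-continuous cp map $S^{**}\to V$.
\end{lem}

Parts (a)--(c) are contained in Lemmas 2.5(b), 3.1, 3.6(c) and Corollary 3.3 of \cite{NT}. The first claim in (d) is the classical automatic continuity of positive maps on a Banach space with a closed generating cone. For the second, compose the bidual map with the canonical cp projection $V^{**}\to V$. We use (b) to identify $S^*$ and $S^\rd$ whenever only the cones and the topologies matter.

For an operator system $X$ and $p\in X_+$, the \emph{principal order ideal} of $p$ is
$$X_p:=\operatorname{span}\{x\in X:0\le x\le p\},$$
with the matrix cone inherited from $X$.

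\begin{lem}\label{lem:ideal}
(a) $X_p$ is completely order isomorphic to a unital operator system, with $p$ as the unit. If $X$ is a dual operator system, then this unital system is a dual operator system.

\pt (b) If the diagonal entries of $x\in\BM_n(X)_+$ lie in $X_p$, then $x\in\BM_n(X_p)$. In particular, this holds when $0\le x\le y$ for some $y\in\BM_n(X_p)$.

\pt (c) A unital dual operator system which is a $C^*$-system is a von Neumann algebra.
\end{lem}
\begin{proof}
(a) Let $X\subseteq\CL(H)$, and let $H_p$ be the closure of $pH$. The map $t\mapsto p^{1/2}tp^{1/2}$ is a weak$^*$-continuous complete order monomorphism $\CL(H_p)\to\CL(H)$, and it sends $[0,1]$ onto $[0,p]$. Hence it identifies $\{t\in\CL(H_p):p^{1/2}tp^{1/2}\in X\}$ with $X_p$.

\pt (b) Choose $r>0$ with $x_{kk}\le rp$ for all $k$. Then $0\le x\le nr(1_n\otimes p)$, so every entry of $x$ has the form $p^{1/2}tp^{1/2}$.

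\pt (c) Such a system $V$ is the range of a unital cp idempotent on the von Neumann algebra $V^{**}$. It is a $C^*$-algebra by \cite[Theorem 3.1]{CE}, and a von Neumann algebra by Sakai's theorem.
\end{proof}

We always regard $X_p$ as a unital operator system in this way.

A unital cp map $y:S\to\CL(H)$ is \emph{maximal} if, for every unital cp map $\varphi:S\to\CL(L)$ and every isometry $J:H\to L$,
\begin{equation}\label{eq:max}
J^*\varphi(\cdot)J=y(\cdot)\quad\text{implies}\quad\varphi(\cdot)J=Jy(\cdot).
\end{equation}
By restricting $J$ to the summands, one sees that direct sums of maximal maps are maximal. Every unital cp map $S\to\CL(H)$ is a compression of a maximal one (see \cite{DM} and \cite[\S 5]{DK}).

\begin{lem}\label{lem:uv}
Let $S$ be a unital complete operator system which is not a $C^*$-system. Then $S$ can be represented unitally on a Hilbert space $H$ so that the inclusion $S\to\CL(H)$ is maximal, and so that there are unit vectors $u,v\in H$ and a contraction $\theta\in S''$ with
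\begin{equation}\label{eq:uv}
\theta v=u\qquad\text{and}\qquad\langle sv,u\rangle=0\quad(s\in S).
\end{equation}
\end{lem}
\begin{proof}
Take a weak$^*$-continuous unital complete order embedding $y_0$ of $S^{**}$ into some $\CL(H_0)$. Let $y:S\to\CL(H_1)$ be a maximal map that compresses to $y_0|_S$, and put $M:=y(S)''$. After replacing $y$ with a countably infinite multiple, we may assume that all normal states of $M$ are vector states.

The weak$^*$-continuous extension $\tilde y:S^{**}\to M$ compresses to $y_0$. It is therefore a unital complete order embedding, and its range is weak$^*$-closed. Since $S$ is not a $C^*$-system, this range is not all of $M$. Hence some non-zero self-adjoint normal functional $f$ on $M$ vanishes on $y(S)$. As $f(1)=0$, we may rescale $f$ so that its Jordan decomposition $f=f_+-f_-$ consists of normal states. Their supports $p_+$ and $p_-$ are orthogonal. Choose unit vectors $\xi_\pm$ implementing $f_\pm$; then $p_\pm\xi_\pm=\xi_\pm$.

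Represent $S$ on $H:=H_1\oplus H_1$ by $y\oplus y$, and set
$$u:=\tfrac1{\sqrt2}(\xi_+,\xi_-),\qquad v:=\tfrac1{\sqrt2}(\xi_+,-\xi_-),\qquad\theta:=(p_+-p_-)\oplus(p_+-p_-).$$
Then $\theta v=u$, and $\langle(y(s)\oplus y(s))v,u\rangle=f(y(s))/2=0$.
\end{proof}

\section{Completion and splitting in dual operator systems}

Let $e_{kl}$ be the matrix units of $\BM_3$. Put $G:=\{(k,l):|k-l|\le1\}$ and
$$E:=\operatorname{span}\{e_{kl}:(k,l)\in G\},\qquad E_i:=\operatorname{span}\{e_{kl}:k,l\in\{i,i+1\}\}\quad(i=1,2).$$
Thus $E=E_1+E_2$, and each $E_i$ is a copy of $\BM_2$.

\begin{defn}
Let $X$ be a matrix ordered space.

\pt (a) A \emph{tridiagonal matrix over $X$} is an element of $E\otimes\BM_n(X)\subseteq\BM_{3n}(X)$ for some $n$. It \emph{splits} if it equals $Z_1+Z_2$ for positive elements $Z_i\in E_i\otimes\BM_n(X)$. We say that $X$ has the \emph{splitting property} if every positive tridiagonal matrix over $X$ splits.

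\pt (b) A linear map $E\to X$ is \emph{completable} if it extends to a cp map $\BM_3\to X$. We say that $X$ has the \emph{completion property} if every cp map $E\to\BM_n(X)$ is completable, for every $n$.
\end{defn}

The space $\BC$ has the splitting property: take for $Z_2$ the Schur complement of the first diagonal block. Consequently, a linear map on $E$ is cp if and only if its restrictions to $E_1$ and $E_2$ are cp. In terms of Choi matrices, the completion property therefore says the following. Whenever the first two of the block matrices
\begin{equation}\label{eq:comp}
\begin{pmatrix}a&b\\b^*&c\end{pmatrix},\qquad
\begin{pmatrix}c&d\\d^*&e\end{pmatrix},\qquad
\begin{pmatrix}a&b&g\\b^*&c&d\\g^*&d^*&e\end{pmatrix}
\end{equation}
over $X$ are positive, there is a matrix $g$ over $X$ for which the third is positive. By padding with zeros, we may allow $a$, $c$ and $e$ to have different sizes.

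\begin{lem}\label{lem:basic}
(a) Every von Neumann algebra has the completion property.

\pt (b) The map $\id_E:E\to E$ is not completable.

\pt (c) If $V$ is a dual operator system, then a norm limit of completable maps $E\to V$ is completable.

\pt (d) The completion property implies the splitting property.

\pt (e) If a complete operator system $X$ with a generating cone has the splitting property, then $X^*$ has the completion property.
\end{lem}
\begin{proof}
(a) In \eqref{eq:comp}, write $b=a^{1/2}xc^{1/2}$ and $d=c^{1/2}ye^{1/2}$, where $x$ and $y$ are contractive matrices over the algebra. With the row $r:=(x^*,1,y)$, conjugate $r^*r+\operatorname{diag}(1-xx^*,0,1-y^*y)$ by $\operatorname{diag}(a^{1/2},c^{1/2},e^{1/2})$. The result is a positive completion.

\pt (b) A cp extension $\Phi:\BM_3\to E$ of $\id_E$ would have $e_{12}$ and $e_{23}$ in its multiplicative domain. This would give $\Phi(e_{13})=e_{13}\notin E$.

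\pt (c) A cp extension of $Q:E\to V$ has norm $\|Q(1)\|$. Thus, extensions of the terms of a convergent sequence have a point-weak$^*$ cluster point.

\pt (d) Suppose that the third matrix in \eqref{eq:comp} is positive with $g=0$. Permuting the blocks and changing a sign, we see that
$$\begin{pmatrix}c&b^*&d\\b&a&0\\d^*&0&e\end{pmatrix}\ge0
\qquad\text{and}\qquad
\begin{pmatrix}a&0&b\\0&e&-d^*\\b^*&-d&c\end{pmatrix}\ge0.$$
These matrices share the block $a\oplus e$, so the completion property gives $h$ with
$$\begin{pmatrix}c&b^*&d&h\\b&a&0&b\\d^*&0&e&-d^*\\h^*&b^*&-d&c\end{pmatrix}\ge0.$$
Compress this matrix by the pair of vectors $(0,1,0,0)$, $(\frac12,0,0,\frac12)$, and then by the pair $(\frac12,0,0,-\frac12)$, $(0,0,1,0)$. With $c_\pm:=\frac12c\pm\frac14(h+h^*)$, we get
$$\begin{pmatrix}a&b\\b^*&c_+\end{pmatrix}\ge0\qquad\text{and}\qquad\begin{pmatrix}c_-&d\\d^*&e\end{pmatrix}\ge0.$$
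Since $c_++c_-=c$, this is a splitting.

\pt (e) Let $Q:E\to\BM_n(X^*)$ be cp. Define a self-adjoint functional on $E\otimes\BM_n(X)$ by $\Lambda(Z):=\sum_{(k,l)\in G}(Q(e_{kl}),Z_{kl})$. It is positive on each $E_i\otimes\BM_n(X)$, and hence positive by the splitting property. Every self-adjoint element of $\BM_{3n}(X)$ is a sum of tensors $\sigma\otimes p$ with $\sigma\in(\BM_{3n})_\sa$ and $p\in X_+$. It is therefore dominated by some $1_{3n}\otimes p'$ with $p'\in X_+$, and this element lies in $E\otimes\BM_n(X)$. By the extension theorem for positive functionals on cofinal subspaces, $\Lambda$ extends to a positive functional on $\BM_{3n}(X)$, which is bounded by Lemma \ref{lem:NT}(d). The corresponding element of $\BM_3(\BM_n(X^*))_+$ is the Choi matrix of a cp extension of $Q$.
\end{proof}

The next result is the main step of the article. It says that over the dual of a system which is not a $C^*$-system, splitting can be forced only by completable maps.

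\begin{prop}\label{prop:rigid}
Let $S$ be a unital complete operator system which is not a $C^*$-system. Let $\Psi:E\to E$ be a self-adjoint linear map such that $(\Psi\otimes\id)(Y)$ splits for every positive tridiagonal matrix $Y$ over $S^*$. Then $\Psi$ is completable.
\end{prop}
\begin{proof}
Take $S\subseteq\CL(H)$ and $u,v,\theta$ as in Lemma \ref{lem:uv}. Let $A\subseteq\CL(H)$ be the $C^*$-algebra generated by $S$, and put $q_{kl}:=\Psi(e_{kl})\in\BM_3$ for $(k,l)\in G$. Let $K:=\BC\oplus H\oplus\BC$, and define $w_1,w_2,w_3:K\to H$ by
$$w_1(\lambda,\xi,\mu):=\lambda u,\qquad w_2(\lambda,\xi,\mu):=\xi,\qquad w_3(\lambda,\xi,\mu):=\mu v.$$
The map $Y:s\mapsto[w_k^*sw_l]_{k,l=1}^3$ is cp, and by \eqref{eq:uv} it sends $S$ into $E\otimes\CL(K)$. Set
$$\omega(s):=(\Psi\otimes\id)(Y(s))={\sum}_{(k,l)\in G}\,q_{kl}\otimes w_k^*sw_l\qquad(s\in S).$$

We first extend $\omega$ to a cp map $\Omega:A\to E\otimes\CL(K)$. Let $F\subseteq K$ be a finite dimensional subspace. The compression of $Y$ to $\BC^3\otimes F$ is a positive tridiagonal matrix over $S^*$. By hypothesis, the compression of $\omega$ to $\BC^3\otimes F$ is a sum of two cp maps with values in the matrix algebras $E_1\otimes\CL(F)$ and $E_2\otimes\CL(F)$. Extend both to $A$ by Arveson's theorem. The sum of the extensions is a cp map
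$$\Omega_F:A\to E\otimes\CL(F)\subseteq E\otimes\CL(K)$$
with $\|\Omega_F\|=\|\Omega_F(1)\|\le\|\omega(1)\|$. Any point-weak$^*$ cluster point $\Omega$ of the net $(\Omega_F)_F$ is as required.

By Stinespring's theorem, $\Omega(t)=R^*\rho(t)R$ for a unital representation $\rho:A\to\CL(L)$ and a bounded operator
$$R=(R_1,R_2,R_3):\BC^3\oplus(\BC^3\otimes H)\oplus\BC^3\to L.$$
Regard $u$ and $v$ as operators $\BC\to H$. Reading off the blocks of $\Omega$, we find
\begin{gather}
R_1^*R_1=q_{11},\quad R_2^*R_1=q_{21}\otimes u,\quad R_2^*R_3=q_{23}\otimes v,\quad R_3^*R_3=q_{33},\label{eq:R1}\\
R_2^*\rho(s)R_2=q_{22}\otimes s\quad(s\in S),\qquad R_1^*\rho(t)R_3\in E\quad(t\in A).\label{eq:R2}
\end{gather}

For $\zeta\in\BC^3$, define $J_\zeta:H\to L$ by $J_\zeta\xi:=R_2(\zeta\otimes\xi)$. By \eqref{eq:R2}, we have $J_\zeta^*\rho(s)J_\zeta=\langle q_{22}\zeta,\zeta\rangle s$ for $s\in S$. Taking $s=1$ shows that $J_\zeta$ is zero or a positive multiple of an isometry. In either case, \eqref{eq:max} gives $\rho(s)J_\zeta=J_\zeta s$. Hence $\rho(t)R_2=R_2(1\otimes t)$ for all $t\in S$, and so for all $t\in A$. Taking adjoints, we obtain
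\begin{equation}\label{eq:inter}
R_2^*\rho(t)=(1\otimes t)R_2^*\qquad(t\in A).
\end{equation}

Now let $t\in A$ be a contraction, and consider the row
$$r:=\big(R_1,\ R_2(1\otimes u),\ \rho(t)R_3\big)$$
of operators from $\BC^3$ to $L$. Put $\lambda_t:=\langle tv,u\rangle$ and $g_t:=R_1^*\rho(t)R_3\in E$. Relations \eqref{eq:R1}--\eqref{eq:inter} and the inequality $R_3^*\rho(t^*t)R_3\le q_{33}$ give
$$0\le r^*r\le\begin{pmatrix}q_{11}&q_{12}&g_t\\q_{21}&q_{22}&\lambda_tq_{23}\\g_t^*&\overline{\lambda_t}q_{32}&q_{33}\end{pmatrix}.$$
Since $\theta\in A''$ and $\langle\theta v,u\rangle=1$, Kaplansky's density theorem provides contractions $t_j\in A$ with $\lambda_{t_j}\to1$. The sequence $(g_{t_j})$ is bounded, so it has a cluster point $g\in E$. In the limit we obtain a positive element of $\BM_3(E)$ whose $(k,l)$-entry is $q_{kl}$ for every $(k,l)\in G$. This is the Choi matrix of a cp extension of $\Psi$.
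\end{proof}

We can now characterize von Neumann algebras by their order structure.

\begin{thm}\label{thm:dual}
For a dual operator system $V$, the following are equivalent.
\begin{enumerate}[(D1)]
\item $V$ has the completion property.
\item $V$ has the splitting property.
\item $V_p$ is a von Neumann algebra for every non-zero $p\in V_+$.
\end{enumerate}
If $V$ is unital, they hold if and only if $V$ is a von Neumann algebra.
\end{thm}
\begin{proof}
$(D1)\Rightarrow(D2)$. This is Lemma \ref{lem:basic}(d).

\pt $(D2)\Rightarrow(D3)$. By Lemma \ref{lem:ideal}, $V_p$ is a unital dual operator system with the splitting property. By parts (e) and (d) of Lemma \ref{lem:basic}, $(V_p)^*$ also has the splitting property. If $V_p$ were not a $C^*$-system, Proposition \ref{prop:rigid} would show that $\id_E$ is completable, contrary to Lemma \ref{lem:basic}(b). Now apply Lemma \ref{lem:ideal}(c).

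\pt $(D3)\Rightarrow(D1)$. Let $Q:E\to\BM_n(V)$ be a non-zero cp map, and let $p$ be the sum of the diagonal entries of $Q(1)$. Then $Q(E)\subseteq\BM_n(V_p)$ by Lemma \ref{lem:ideal}(b), and Lemma \ref{lem:basic}(a) applies.

\pt The last statement follows from Lemma \ref{lem:basic}(a) and the equality $V_1=V$.
\end{proof}

\begin{defn}
A dual operator system satisfying (D1)--(D3) is \emph{locally von Neumann}. A complete operator system $S$ with a generating cone is \emph{simplicial} if $S^\rd$ is locally von Neumann.
\end{defn}

\section{Tridiagonal retracts}

Throughout this section, $S$ is a complete operator system with a generating cone.

\begin{defn}
A finite dimensional unital operator system $F$ is an \emph{approximate matrix retract} of $S$, written $F\prec S$, if $\id_F$ is in the closure of
$$\mathcal C(F,S):=\{\beta\circ\alpha:\ n\in\BN;\ \alpha:F\to\BM_n(S)\text{ and }\beta:\BM_n(S)\to F\text{ are cp}\}.$$
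\end{defn}

No bound is imposed on $n$, $\|\alpha\|$ or $\|\beta\|$. Taking direct sums shows that $\mathcal C(F,S)$ is a convex cone. If $F'$ is another finite dimensional unital operator system, then
\begin{equation}\label{eq:prec}
F\prec F'\prec S\ \Longrightarrow\ F\prec S,\qquad\text{and}\qquad F\prec F'\ \Longrightarrow\ F^*\prec(F')^*.
\end{equation}
For the first implication, insert amplifications of the maps approximating $\id_{F'}$ into the middle of $F\to\BM_n(F')\to F$. For the second, take dual maps and use \eqref{eq:pair}.

We write $\Tr$ for the trace of a linear map on a finite dimensional vector space.

\begin{lem}\label{lem:HB}
If $E\not\prec S$, then there is a self-adjoint linear map $\Psi:E\to E$ with $\Tr\Psi<0$ such that $(\Psi\otimes\id)(Y)$ splits for every positive tridiagonal matrix $Y$ over $S^\rd$.
\end{lem}
\begin{proof}
The form $(\Psi,\Phi)\mapsto\Tr(\Psi\circ\Phi)$ is real and non-degenerate on the self-adjoint linear maps of $E$. Separating $\id_E$ from the closure of $\mathcal C(E,S)$, we get a self-adjoint $\Psi$ with
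\begin{equation}\label{eq:sep}
\Tr\Psi<0\le\Tr(\Psi\circ\Phi)\qquad(\Phi\in\mathcal C(E,S)).
\end{equation}

Fix $n$, and let $D\subseteq E\otimes\BM_n(S^\rd)$ be the convex cone of matrices that split. In a splitting $Z=Z_1+Z_2$ we have $0\le Z_i\le Z$. Since $S^\rd$ is an operator system, this gives $\|Z_i\|\le\|Z\|$. Hence $D$ meets the closed unit ball in a weak$^*$-compact set, and $D$ is weak$^*$-closed by the Krein--\v{S}mulian theorem.

Let $Y\in E\otimes\BM_n(S^\rd)$ be positive, and suppose that $Z:=(\Psi\otimes\id)(Y)\notin D$. Then there is a self-adjoint $P\in E\otimes\BM_n(S)$ such that
$$(Z,P)<0\le(Z',P)\qquad(Z'\in D).$$
The inequalities on the right say that $[P_{kl}]_{k,l\in\{i,i+1\}}$ is positive for $i=1,2$. Thus $\alpha(e_{kl}):=P_{kl}$ defines a cp map $\alpha:E\to\BM_n(S)$. The positivity of $Y$ says that $\beta(x):=\sum_{(k,l)\in G}(Y_{kl},x)e_{kl}$ defines a cp map $\beta:\BM_n(S)\to E$. Since $\Psi(\beta(x))=\sum_{(k,l)\in G}(Z_{kl},x)e_{kl}$, we get
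$$\Tr(\Psi\circ\beta\circ\alpha)={\sum}_{(k,l)\in G}(Z_{kl},P_{kl})=(Z,P)<0,$$
which contradicts \eqref{eq:sep}.
\end{proof}

\begin{lem}\label{lem:unital}
If $S$ is unital and is not a $C^*$-system, then $E\prec S$ and $E^*\prec S$.
\end{lem}
\begin{proof}
Suppose that $E\not\prec S$, and take $\Psi$ from Lemma \ref{lem:HB}. By Proposition \ref{prop:rigid}, $\Psi$ extends to a cp map $\hat\Psi:\BM_3\to\BM_3$ with range in $E$, so that $\Tr\hat\Psi=\Tr\Psi<0$. However, writing $\hat\Psi(x)=\sum_jk_j^*xk_j$ gives $\Tr\hat\Psi=\sum_j|\Tr k_j|^2\ge0$. This contradiction proves that $E\prec S$.

The system $E^*$ is not a $C^*$-system. Otherwise it would be a von Neumann algebra, and its dual $E$ would have the completion property by parts (a), (d) and (e) of Lemma \ref{lem:basic}, contrary to part (b). The first paragraph therefore gives $E\prec E^*$. By \eqref{eq:prec}, we get $E^*\prec E$, and then $E^*\prec S$.
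\end{proof}

The following dichotomy is our main structural result. Condition (S3) plays the part of the Riesz decomposition property in And\^o's theorem.

\begin{thm}\label{thm:dich}
For a complete operator system $S$ with a generating cone, the following are equivalent.
\begin{enumerate}[(S1)]
\item $S$ is simplicial.
\item $S^{**}$ is locally von Neumann.
\item For each $n$, every cp map $E\to\BM_n(S)$ is a norm limit of completable maps $E\to\BM_n(S)$.
\item $E$ is not an approximate matrix retract of $S$.
\end{enumerate}
\end{thm}
\begin{proof}
$(S1)\Rightarrow(S2)$. The operator system $S^\rd$ has a generating cone and the splitting property. By Lemmas \ref{lem:basic}(e) and \ref{lem:NT}(b), $S^{**}$ has the completion property.

\pt $(S2)\Rightarrow(S3)$. A cp map $Q:E\to\BM_n(S)$ extends to a cp map $\BM_3\to\BM_n(S^{**})$. By Lemma \ref{lem:NT}(a), the Choi matrix of this extension is a weak$^*$-limit of positive matrices over $S$. Hence $Q$ lies in the weak closure of the set of completable maps $E\to\BM_n(S)$. This set is convex, so $Q$ lies in its norm closure.

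\pt $(S3)\Rightarrow(S4)$. By (S3) and Lemma \ref{lem:basic}(c), every map in the closure of $\mathcal C(E,S)$ is completable. By Lemma \ref{lem:basic}(b), $\id_E$ is not such a map.

\pt $(S4)\Rightarrow(S1)$. Take $\Psi$ from Lemma \ref{lem:HB}, and suppose that $U:=(S^\rd)_p$ is not a von Neumann algebra for some non-zero $p$. By Lemma \ref{lem:ideal}, $U$ is a unital complete operator system which is not a $C^*$-system. Lemma \ref{lem:unital} gives $E^*\prec U$. We claim that
\begin{equation}\label{eq:claim}
\Tr(\beta\circ\alpha\circ\Psi^*)\ge0
\end{equation}
for all cp maps $\alpha:E^*\to\BM_n(U)$ and $\beta:\BM_n(U)\to E^*$, where $\Psi^*$ is the dual map of $\Psi$. Letting $\beta\circ\alpha$ tend to $\id_{E^*}$ will then give $\Tr\Psi=\Tr\Psi^*\ge0$, a contradiction.

Let $(\varepsilon_{kl})_{(k,l)\in G}$ be the basis of $E^*$ dual to $(e_{kl})_{(k,l)\in G}$. The element $\sum e_{kl}\otimes\varepsilon_{kl}$ of $\BM_3(E^*)$ is positive, since it represents the inclusion $E\to\BM_3$. Hence $Y:=\sum e_{kl}\otimes\alpha(\varepsilon_{kl})$ is a positive tridiagonal matrix over $U\subseteq S^\rd$. The matrix $Z:=(\Psi\otimes\id)(Y)$ has entries $Z_{kl}=\alpha(\Psi^*\varepsilon_{kl})\in\BM_n(U)$. It splits over $S^\rd$, say $Z=Z_1+Z_2$. By Lemma \ref{lem:ideal}(b), $Z_1$ and $Z_2$ are matrices over $U$. Therefore
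$$\Tr(\beta\circ\alpha\circ\Psi^*)=\sum_{(k,l)\in G}\beta(Z_{kl})(e_{kl})=\sum_{i=1}^2\ \sum_{k,l\in\{i,i+1\}}\beta\big((Z_i)_{kl}\big)(e_{kl}).$$
Each inner sum is the pairing \eqref{eq:pair} of an element of $\BM_2(E^*)_+$ with the element $[e_{kl}]_{k,l\in\{i,i+1\}}$ of $\BM_2(E)_+$. This proves \eqref{eq:claim}.
\end{proof}

By \cite{JN}, a complete operator system is \emph{approximately unital} if and only if its bidual is unital, and such a system has a generating cone. This class contains the unital complete operator systems, the $C^*$-algebras and the completions of the operator systems of tolerance relations.

\begin{cor}\label{cor:predual}
(a) An approximately unital complete operator system $S$ is simplicial if and only if $S^{**}$ is a von Neumann algebra, if and only if $S^\rd\cong M_\#$ for a von Neumann algebra $M$.

\pt (b) A unital dual operator system $V$ is a von Neumann algebra if and only if $V_\#$ is simplicial, that is, if and only if $V_\#$ satisfies (S3).
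\end{cor}
\begin{proof}
(a) The first equivalence follows from Theorems \ref{thm:dich} and \ref{thm:dual}. If $M:=S^{**}$ is a von Neumann algebra, then $S^\rd\cong M_\#$ by Lemma \ref{lem:NT}(b). Conversely, if $S^\rd\cong M_\#$, then Lemma \ref{lem:NT} shows that $S^{**}$ is completely order isomorphic to $M$, so it has the completion property.

\pt (b) By Lemma \ref{lem:NT}, $(V_\#)^\rd$ is completely order isomorphic to $V$. Now apply Theorems \ref{thm:dual} and \ref{thm:dich}.
\end{proof}

\section{Tensor products and factorization}\label{sec:tensor}

Let $S$ and $T$ be operator systems. For cp maps $\varphi:S\to\CL(L)$ and $\psi:T\to\CL(L)$ with commuting ranges, put $(\varphi\cdot\psi)(s\otimes t):=\varphi(s)\psi(t)$. Consider the following cones in $\BM_N(S\otimes T)$:
\begin{align*}
C_N(S,T)&:=\{z:(\varphi\cdot\psi)^{(N)}(z)\ge0\text{ for all such }\varphi,\psi\},\\
D_N(S,T)&:=\{\gamma^*(x\otimes y)\gamma:\ k,l\in\BN;\ x\in\BM_k(S)_+;\ y\in\BM_l(T)_+;\ \gamma\in\BM_{kl,N}\}.
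\end{align*}
If $S$ and $T$ are unital, the cones $C_N$ define $S\otimes_\rc T$, and $z$ is positive over $S\otimes_{\max}T$ when $z+\epsilon1\in D_N$ for all $\epsilon>0$. The spatial tensor product is $S\otimes_{\min}T$. The identity maps $S\otimes_{\max}T\to S\otimes_\rc T\to S\otimes_{\min}T$ are cp (see \cite{KPTT}).

Theorem \ref{thm:dich} reduces the separation of these cones to the single pair $(E,E)$. The calculation for this pair is a form of Tsirelson's bound \cite{Tsi} for the CHSH expression.

\begin{lem}\label{lem:CHSH}
There are $z_0\in C_1(E,E)$ and a self-adjoint functional $\lambda_0$ on $E\otimes E$ such that $\lambda_0\ge0$ on $D_1(E,E)$ and $\lambda_0(z_0)<0$.
\end{lem}
\begin{proof}
Let $\delta_1,\delta_2,\delta_3$ be the standard basis of $\BC^3$, and put
$$f_1:=\delta_1\otimes\delta_2,\quad f_2:=\delta_2\otimes\delta_1,\quad f_3:=\delta_3\otimes\delta_2,\quad f_4:=\delta_2\otimes\delta_3.$$
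Let $\Pi$ be the projection onto their span. Let $B=\Pi B\Pi$ be the operator with matrix
$$\begin{pmatrix}0&1&0&-1\\1&0&1&0\\0&1&0&1\\-1&0&1&0\end{pmatrix}$$
with respect to $f_1,\dots,f_4$. Then $\Pi,B\in E\otimes E$ and $B^2=2\Pi$. Set
$$z_0:=\sqrt2\,\Pi+B,\qquad\lambda_0(x):=\Tr\big((\Pi-B)x\big).$$
Then $z_0$ is positive in $\BM_3\otimes\BM_3$, and $\lambda_0(z_0)=4\sqrt2-8<0$.

By Lemma \ref{lem:basic}(a), commuting cp maps $\varphi$ and $\psi$ on $E$ extend to cp maps from $\BM_3$ to $\varphi(E)''$ and $\psi(E)''$. The extensions commute, so their product is positive on $\BM_3\otimes\BM_3$. Thus $z_0\in C_1(E,E)$.

Since positive matrices over $E$ split, every element of $D_1(E,E)$ is a sum of positive elements of the four algebras $E_i\otimes E_j$. The support of each of these algebras contains two cyclically adjacent vectors $f_k,f_l$ and is orthogonal to the other two. On that algebra, $\lambda_0$ is the vector functional of $f_k-B_{kl}f_l$. Hence $\lambda_0\ge0$ on $D_1(E,E)$.
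\end{proof}

\begin{prop}\label{prop:entangle}
Let $S$ and $T$ be complete operator systems with generating cones, neither of which is simplicial. Then there are $N\in\BN$, $z\in C_N(S,T)$ and a functional $\Lambda\in\BM_N^*\otimes S^*\otimes T^*$ such that $\Lambda\ge0$ on $D_N(S,T)$ and $\Lambda(z)<0$.
\end{prop}
\begin{proof}
By Theorem \ref{thm:dich}, there are cp maps
$$E\xrightarrow{\ \alpha\ }\BM_n(S)\xrightarrow{\ \beta\ }E\qquad\text{and}\qquad E\xrightarrow{\ \alpha'\ }\BM_m(T)\xrightarrow{\ \beta'\ }E$$
whose compositions are so close to $\id_E$ that $\lambda_0\big((\beta\alpha\otimes\beta'\alpha')(z_0)\big)<0$. Put $N:=nm$, identify $\BM_n(S)\otimes\BM_m(T)$ with $\BM_N(S\otimes T)$, and set
$$z:=(\alpha\otimes\alpha')(z_0),\qquad\Lambda:=\lambda_0\circ(\beta\otimes\beta').$$
Then $\Lambda(z)<0$. Let $\varphi$ and $\psi$ be commuting cp maps from $S$ and $T$ to $\CL(L)$. The maps $\varphi^{(n)}\circ\alpha$ and $\psi^{(m)}\circ\alpha'$ commute when regarded as maps into $\BM_n\otimes\BM_m\otimes\CL(L)$, and their product sends $z_0$ to $(\varphi\cdot\psi)^{(N)}(z)$. Hence $z\in C_N(S,T)$.

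Finally, consider $\gamma^*(x\otimes y)\gamma\in D_N(S,T)$. Let $c_n\in\BM_n(\BM_n)_+$ be the matrix of matrix units. Then $c_n\otimes x$ is a positive $nk\times nk$ matrix over $\BM_n(S)$, and $c_m\otimes y$ is a positive $ml\times ml$ matrix over $\BM_m(T)$. Compressing their tensor product by the column vector formed from the $nmkl$ entries of $\gamma$ gives $\gamma^*(x\otimes y)\gamma$. Thus $D_N(S,T)\subseteq D_1(\BM_n(S),\BM_m(T))$. The map $\beta\otimes\beta'$ sends the latter cone into $D_1(E,E)$, so $\Lambda\ge0$ on $D_N(S,T)$.
\end{proof}

This gives the noncommutative Barker theorem.

\begin{thm}\label{thm:barker}
Let $S$ and $T$ be unital complete operator systems.

\pt (a) $S\otimes_\rc T=S\otimes_{\max}T$ if and only if $S$ or $T$ is a $C^*$-system.

\pt (b) If $S\otimes_{\min}T=S\otimes_{\max}T$, then $S$ or $T$ is a $C^*$-system.

\pt (c) If $S$ and $T$ are finite dimensional, then $S\otimes_{\min}T=S\otimes_{\max}T$ if and only if $S$ or $T$ is a $C^*$-algebra.
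\end{thm}
\begin{proof}
(a) If neither is a $C^*$-system, then neither is simplicial, by Corollary \ref{cor:predual}(a). Take $z$ and $\Lambda$ from Proposition \ref{prop:entangle}. Then $z$ is positive over $S\otimes_\rc T$. It is not positive over $S\otimes_{\max}T$, since $\Lambda(z+\epsilon1)<0$ for small $\epsilon>0$.

The converse is due to Kavruk \cite{Ka20}; we recall the argument. Suppose that $S^{**}$ is a von Neumann algebra. By \cite[\S 5]{KPTT}, cp maps $S\otimes_{\max}T\to\BM_n$ correspond to cp maps $S\to\BM_n(T^\rd)$. By Lemma \ref{lem:NT}(d), they extend to cp maps on $S^{**}\otimes_{\max}T$, which equals $S^{**}\otimes_\rc T$ by \cite[Theorem 6.7]{KPTT}. They are therefore cp on $S\otimes_\rc T$, and the two matrix cones agree.

\pt (b) This follows from (a), since the commuting cones lie between the other two.

\pt (c) A finite dimensional $C^*$-system is a $C^*$-algebra, and finite dimensional $C^*$-algebras are nuclear operator systems \cite{KPTT}. Now use (b).
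\end{proof}

In (b), one cannot conclude that a factor is nuclear. Kirchberg's pair $C^*(\mathbb F_\infty)$, $\CL(\ell^2)$ is a counterexample \cite{Kir}.

Without units, the full equivalence can be stated through the dual. Let $V$ be a dual operator system. A cp map $\omega:S\to V$ is \emph{factorable} if it is a composition of cp maps $S\to A\to V$ for some $C^*$-algebra $A$. It is \emph{locally factorable} if $\omega|_{S_h}$ is factorable for every $h\in S_+$.

\begin{thm}\label{thm:factor}
Let $S$ be a complete operator system with a generating cone, and let $V$ be a dual operator system. The following are equivalent.
\begin{enumerate}[(F1)]
\item For each $n$, every cp map $S\to\BM_n(V)$ is locally factorable.
\item $S$ is simplicial or $V$ is locally von Neumann.
\end{enumerate}
If $S$ is approximately unital, then ``locally factorable'' may be replaced by ``factorable''.
\end{thm}
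\begin{proof}
$(F1)\Rightarrow(F2)$. Suppose that $S$ is not simplicial. Let $W:=\BM_m(V)$, and let $Q:E\to W$ be cp. We show that $Q$ is completable. By Theorem \ref{thm:dich} and Lemma \ref{lem:basic}(c), it suffices to treat $Q\beta\alpha$, where $\alpha:E\to\BM_n(S)$ and $\beta:\BM_n(S)\to E$ are cp.

Using the matrix units $e_{ij}$ of $\BM_n$, define a cp map
$$\omega:S\to\BM_n(W),\qquad\omega(s):=[Q\beta(e_{ij}\otimes s)]_{i,j}.$$
Then $Q\beta(x)=\sum_{i,j}\omega(x_{ij})_{ij}$, so $Q\beta$ is $\omega^{(n)}$ followed by a scalar compression. By Lemma \ref{lem:ideal}(b), $\alpha(E)\subseteq\BM_n(S_h)$, where $h$ is the sum of the diagonal entries of $\alpha(1)$. Since $\omega|_{S_h}$ is factorable, $Q\beta\alpha$ is a composition of cp maps $E\to A\to W$ for a $C^*$-algebra $A$. The first map extends to a cp map $\BM_3\to A^{**}$ by Lemma \ref{lem:basic}(a). The second extends to a cp map $A^{**}\to W$ by Lemma \ref{lem:NT}(d). Hence $Q\beta\alpha$ is completable.

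\pt $(F2)\Rightarrow(F1)$. Let $W:=\BM_n(V)$. Let $\omega:S\to W$ be cp, with cp extension $\tilde\omega:S^{**}\to W$, and let $h\in(S^{**})_+$. The restriction of $\tilde\omega$ to $(S^{**})_h$ is the composition
$$(S^{**})_h\to W_{\tilde\omega(h)}\to W.$$
If $S$ is simplicial, the first space is a von Neumann algebra by Theorem \ref{thm:dich}. If $V$ is locally von Neumann, then so is $W$, by (D1), and the second space is a von Neumann algebra (or zero). Taking $h\in S_+$ proves (F1). If $S^{**}$ is unital, taking $h=1$ shows that $\omega$ itself is factorable.
\end{proof}

Recall that a unital operator system $S$ is \emph{nuclear} if $S\otimes_{\min}T=S\otimes_{\max}T$ for every unital $T$. Consider the four dimensional Namioka--Phelps test system
$$\mathcal W:=\{a\in\ell^\infty_6:a_1+a_2=a_3+a_4=a_5+a_6\}.$$
Kavruk proved that $S\otimes_{\min}\mathcal W=S\otimes_{\max}\mathcal W$ implies nuclearity of $S$ when $S$ is a unital $C^*$-algebra \cite{Ka15}, and more generally when $S$ is a $C^*$-system \cite{Ka20}. (A three dimensional detector for $C^*$-algebras was recently found by Harris \cite{Har}.) Theorem \ref{thm:barker} removes the assumption on $S$.

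\begin{cor}\label{cor:detect}
A unital complete operator system $S$ is nuclear if and only if $S\otimes_{\min}\mathcal W=S\otimes_{\max}\mathcal W$.
\end{cor}
\begin{proof}
The cone of $\mathcal W$ is a cone over a cube, so it has eight extreme rays. Thus $\mathcal W$ is neither $\BC^4$ nor $\BM_2$, and it is not a $C^*$-system. If the two tensor products agree, then $S$ is a $C^*$-system by Theorem \ref{thm:barker}(b), and it is nuclear by Kavruk's theorem. The converse is immediate.
\end{proof}

We close by showing that the level $N$ in Proposition \ref{prop:entangle} has no universal bound. Fix $n\in\BN$ and put $S:=\mathrm{OMAX}_1(\BM_2)$ and $R:=\mathrm{OMIN}_n(\BM_{n+1})$, in the notation of \cite{Xha}. Thus $S$ has the cone of $\BM_2$ at level one, and every positive map on $S$ is cp. Similarly, $R$ has the cones of $\BM_{n+1}$ up to level $n$, and every $n$-positive map into $R$ is cp. A $C^*$-algebra that is unitally order isomorphic to $\BM_k$ is isomorphic to $\BM_k$, and $\BM_k$ has $(k-1)$-positive maps that are not cp when $k\ge2$. Hence none of $S$, $R$ and $T:=R^*$ is a $C^*$-algebra.

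A positive functional on $\BM_n(S\otimes_{\max}T)$ corresponds to a cp map $S\to\BM_n(R)$. This map is positive, and hence cp, as a map into $\BM_n(\BM_{n+1})$. The identity $\BM_{n+1}\to R$ is also cp. So the map factors through a matrix algebra, and the functional is positive on $\BM_n(S\otimes_{\min}T)$. The minimal and maximal cones of $S\otimes T$ therefore agree up to level $n$, while by Theorem \ref{thm:barker}(c) they differ at some higher level.

\end{document}
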